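\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\tG}{\widetilde G}
\newcommand{\tX}{\widetilde X}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hH}{\widehat H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title[Almost non-negative scalar curvature]{Aspherical manifolds with almost non-negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a scalar curvature version of Gromov's almost flat manifold theorem. Let $M^n$ be a closed oriented aspherical manifold whose fundamental group satisfies a form of the strong Novikov conjecture. We show that if $M$ carries a metric with $R\geq-\varepsilon(n,k)\lambda_k$, where $\lambda_k$ is the $k$-th eigenvalue of the Laplacian, then $M$ is homeomorphic to an infranilmanifold. No bound on the Ricci curvature, the volume or the diameter is assumed.
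\end{abstract}

\maketitle

\section{Introduction}

Scalar curvature is the weakest of the classical curvature invariants, yet a lower bound on it can determine a manifold completely. The model case is the Geroch conjecture, proved by Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL80}: a metric of non-negative scalar curvature on $\mathbb T^n$ is flat. The same rigidity holds on closed manifolds which admit a metric of non-positive sectional curvature \cite{GL83}, and on closed aspherical manifolds whose fundamental group satisfies the strong Novikov conjecture \cite{Ros}. A proof for all closed aspherical manifolds has recently appeared in \cite{OAI}.

Gromov \cite{G14} and Sormani \cite{Sor} asked what remains of this rigidity when the scalar curvature is only almost non-negative. Chu and Lee \cite{CL} proved convergence to a flat torus for non-collapsing sequences which are conformal to metrics of controlled geometry. Their argument also produces Ricci-flat limits on any manifold of non-positive Yamabe invariant. Stability has further been obtained for three-tori under additional geometric bounds \cite{ABK,BC}, and under a lower bound on the Ricci curvature \cite{HKMPR,BX}. These results start from a torus or from a non-collapsing assumption. They leave aside the topological form of the question: which aspherical manifolds carry metrics of almost non-negative scalar curvature at all?

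For stronger curvature conditions the answer is known. By Gromov \cite{G78} and Ruh \cite{Ruh}, a closed manifold with $|\sec|\cdot\diam^2\leq\ve(n)$ is an infranilmanifold. For aspherical manifolds the same conclusion holds up to homeomorphism if $\sec\cdot\diam^2\geq-\ve(n)$, by Fukaya--Yamaguchi \cite{FY}, or if $\Ric\cdot\diam^2\geq-\ve(n)$, by Kapovitch--Wilking \cite{KW}. For scalar curvature one first has to decide how to measure the size of a manifold. The diameter is unsuitable, since distances can be shortened drastically at an arbitrarily small cost in scalar curvature \cite{LNN,KX}. So is the volume, as the product of a hyperbolic surface with a short circle shows. We prove that the spectrum of the Laplacian does the job.

Write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the eigenvalues of $-\Delta$ on a closed connected manifold. We call a discrete group \emph{admissible} if the Baum--Connes assembly map \cite{BCH} is rationally injective for each of its central extensions by $\mathbb Z/2$. Fundamental groups of closed manifolds of non-positive sectional curvature are admissible \cite{Kas}. So are all groups which embed coarsely in Hilbert space \cite{STY}. These include amenable groups, hyperbolic groups and linear groups \cite{GHW}.

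\begin{thm}\label{main}
For all $n\geq2$ and $k\geq1$ there is $\ve(n,k)>0$ with the following property. Let $(M,g)$ be a closed oriented Riemannian $n$-manifold such that
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $M$ is aspherical and $\pi_1(M)$ is admissible;
\item[(ii)] $R(g)\geq-\ve(n,k)\,\lambda_k(M,g)$.
\end{enumerate}
Then $\pi_1(M)$ is virtually nilpotent, and $M$ is homeomorphic to an infranilmanifold.
\end{thm}

\begin{rem}
The conclusion is optimal. By \cite{LY}, a bound $\Ric\cdot\diam^2\geq-1$ implies $\lambda_1\geq c(n)\,\diam^{-2}$. Hence the almost flat metrics on an infranilmanifold satisfy (ii) with any prescribed $\ve>0$. For the same reason, Theorem \ref{main} extends the topological conclusions of \cite{G78,FY,KW} to scalar curvature, within the class of manifolds in (i).
\end{rem}

\begin{rem}
Suppose that $|\Ric(h)|_h+\diam(M,h)\leq\Lambda$ and $\Lambda^{-1}h\leq g\leq\Lambda h$. Then $\lambda_1(M,g)\geq c(n,\Lambda)$ by \cite{LY}, so (ii) holds once $R(g)\geq-\delta(n,\Lambda)$. This covers the metrics $g=u^{4/(n-2)}h$ with $u$ bounded above and below, as in \cite[Theorem 1.2]{CL}, with no bound on the injectivity radius or the volume. A lower bound on $\Ric(h)$ is in fact enough.
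\end{rem}

Read in the other direction, the theorem bounds every eigenvalue in terms of a lower bound on the scalar curvature. This gives a quantitative form of the rigidity theorem of Gromov--Lawson, with a constant that does not depend on the manifold.

\begin{thm}\label{main2}
Let $X$ be a closed oriented $n$-manifold which admits a non-flat metric of non-positive sectional curvature. Let $M=X$, or let $M$ be a closed connected spin $n$-manifold with a map of non-zero degree to $X$. Then every metric $g$ on $M$ with $R(g)\geq-1$ satisfies
\[
\lambda_k(M,g)\leq C(n,k)\qquad\text{for all }k\geq1.
\]
\end{thm}

Spinorial upper bounds for the bottom of the spectrum of the universal cover were obtained by Wang--Zhu, see \cite{WZ}. Ammann--Sprouse \cite{AS} characterized nilmanifolds by small Dirac eigenvalues, under two-sided bounds on the sectional curvature.

\begin{rem}
Both theorems follow from Theorem \ref{index}, which needs no assumption on the group. It says that under (ii) the higher index of the Dirac operator comes from at most $k$ virtually nilpotent subgroups. We do not know whether admissibility can be removed from Theorem \ref{main}. The proof gives no explicit value of $\ve(n,k)$.
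\end{rem}

Proofs of results of this kind usually compare volumes of balls, which scalar curvature does not allow. Our substitute is a doubling inequality for the spectral profile of the covering space, that is, for the least volume of a set with Dirichlet eigenvalue at most $\lambda$. Where the Dirac operator has small spectrum there is an almost parallel spinor. We multiply a function by this spinor, pass to an approximate eigenspinor, and take its norm. By the twistor identity underlying Friedrich's estimate \cite{Fr}, this lowers the Rayleigh quotient by a definite factor, while the support grows only by a bounded factor. We then intersect an almost optimal function with its translates, in the spirit of Hamidoune's isoperimetric method \cite{Ham}, and obtain an approximate group. The structure theorem of Breuillard--Green--Tao \cite{BGT}, which they used to prove a generalized Margulis lemma, turns it into a virtually nilpotent subgroup. This is carried out in Section \ref{estimates}. In Section \ref{stability} we show that these subgroups carry the index.

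\section{A-priori estimates on the covering space}\label{estimates}

In this section $(M_m,g_m)$ is a sequence of closed connected oriented $n$-manifolds, $n\geq2$, and $\tM_m\to M_m$ are connected regular coverings with deck groups $\Gamma_m$. We assume
\begin{equation*}
{\bf (A)}:\quad
\left\{
\begin{array}{l}
\lambda_k(M_m,g_m)\geq1;\\[1mm]
R(g_m)\geq-4\ve_m,\quad \ve_m\to0;\\[1mm]
\tM_m\text{ has a spin structure to which all of $\Gamma_m$ lifts}.
\end{array}
\right.
\end{equation*}
We drop the index $m$. The symbol $o(1)$ refers to $m\to\infty$, and we pass to subsequences freely. Functions and spinors are of class $W^{1,2}$, and pointwise statements hold almost everywhere. The support of $f$ means $\{f\neq0\}$. We write $|A|$ for the measure of a set, $\|\cdot\|$ for the $L^2$ norm, and
\[
E(f)=\int|\nabla f|^2,\qquad Q(f)=E(f)/\|f\|^2 .
\]

Let $D$ be the Dirac operator of $\tM$. We also let it act on spinors with coefficients in a fixed Hilbert space. It is self-adjoint with domain $W^{1,2}$, and the Lichnerowicz formula gives
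\begin{equation}\label{lich}
\|\nabla\Phi\|^2\leq\|D\Phi\|^2+\ve\|\Phi\|^2 .
\end{equation}
For a function or a spinor $\Phi$ on $\tM$, define a function on $M$ by
\[
\rho_\Phi(x)=\Big(\sum_{\gamma\in\Gamma}|\Phi(\gamma x)|^2\Big)^{1/2}.
\]
Then $\|\rho_\Phi\|=\|\Phi\|$, and Kato's inequality gives $E(\rho_\Phi)\leq\|\nabla\Phi\|^2$. We use the same letter for a function on $M$ and for its lift to $\tM$.

\subsection{Cut-off functions and clusters}
No cut-off functions with small gradient are available. We use instead functions whose gradient is small as a multiplier. They come from the classical Hardy inequality for positive supersolutions.

\begin{lma}\label{hardy}
Let $Y$ be a complete Riemannian manifold, $A\subset Y$ a measurable set, $\lambda>0$ and $L\geq1$. Suppose that $0\leq f\leq1$ and $f=1$ on $A$. Then there is a function $0\leq\chi\leq1$ with $\chi=1$ on $A$ such that
\begin{equation}\label{hardy1}
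|\{\chi>0\}\setminus A|+\lambda^{-1}E(\chi)\leq e^{2L}\int_{Y\setminus A}\big(f^2+\lambda^{-1}|\nabla f|^2\big)
\end{equation}
and, for all $\varphi$,
\begin{equation}\label{hardy2}
\int_Y|\nabla\chi|^2\varphi^2\leq\frac4{L^2}\int_Y\big(|\nabla\varphi|^2+\lambda\varphi^2\big).
\end{equation}
\end{lma}

\begin{proof}
Let $w$ minimize $\int(w^2+\lambda^{-1}|\nabla w|^2)$ among functions with $w\geq1$ on $A$. By truncation, $0\leq w\leq1$. Comparison with $f$ shows that $\int_{Y\setminus A}(w^2+\lambda^{-1}|\nabla w|^2)$ is at most the integral in \eqref{hardy1}. Since non-negative functions may be added to $w$, we have $\Delta w\leq\lambda w$ weakly. Testing with $\varphi^2/(w+\delta)$, where $\varphi\in C_c^\infty$ and $\delta>0$, gives
\[
\int\varphi^2|\nabla\log(w+\delta)|^2\leq2\int|\varphi||\nabla\varphi||\nabla\log(w+\delta)|+\lambda\int\varphi^2 .
\]
So the left side is at most $4\int|\nabla\varphi|^2+2\lambda\int\varphi^2$. Let $\delta\to0$ and take $\chi=(1+L^{-1}\log w)_+$. This gives \eqref{hardy2}. Since $\chi=0$ where $w\leq e^{-L}$, and $|\nabla\chi|\leq e^L|\nabla w|$, we also obtain \eqref{hardy1}.
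\end{proof}

Let $G\subset M$ be a sequence of sets of positive measure. A \emph{cut-off for $G$} is a sequence of functions $0\leq h\leq1$, vanishing outside $G$, such that
\begin{equation}\label{cut}
|G\cap\{h<1\}|+E(h)=o(|G|),\qquad
\int|\nabla h|^2\varphi^2\leq o(1)\int\big(|\nabla\varphi|^2+\varphi^2\big)
\end{equation}
uniformly in $\varphi$. Taking $\varphi=\rho_\Phi$, we see that the last inequality also holds for spinors $\Phi$ on $\tM$. In particular, multiplication by $h$ preserves $W^{1,2}$.

Suppose that $0\leq h_0\leq1$ vanishes outside $G$ and
\begin{equation}\label{precut}
\int_G(1-h_0)^2+E(h_0)=o(|G|).
\end{equation}
Then there is a cut-off for $G$ which vanishes wherever $h_0$ does. Indeed, apply Lemma \ref{hardy} with $A=\{h_0=0\}$, $f=1-h_0$, $\lambda=1$ and $L\to\infty$ slowly, and take $h=1-\chi$.

We call a sequence of non-zero functions $\varphi$ on $M$ \emph{slow} if $Q(\varphi)\to0$. If $k=1$, the Poincar\'e inequality shows that slow sequences are asymptotically constant, and the next lemma holds with $G_1=M$.

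\begin{lma}\label{cluster}
After passing to a subsequence, there are disjoint sets $G_1,\dots,G_j\subset M$, with $1\leq j\leq k$, and cut-offs $h_i$ for $G_i$, with the following property. Every slow sequence $\varphi$, along any subsequence, satisfies
\begin{equation}\label{step}
\Big\|\varphi-\sum_ic_i\mathbf 1_{G_i}\Big\|=o(\|\varphi\|)
\end{equation}
for suitable sequences of constants $c_i$.
\end{lma}

\begin{proof}
Let $j$ be the largest number of slow sequences with pairwise disjoint supports that exist along some subsequence. Constants are slow and $\lambda_k\geq1$, so $1\leq j\leq k$. Fix such a subsequence and such functions $\varphi_1,\dots,\varphi_j\geq0$.

For $c>0$, the functions $(\varphi_i-c)_+$ and $\min\{\varphi_i,(c-\varphi_i)_+\}$ have disjoint supports inside that of $\varphi_i$, and their energies are at most $E(\varphi_i)$. By continuity, choose $c$ so that their norms agree. By the maximality of $j$, both norms are $o(\|\varphi_i\|)$. Hence $\varphi_i=c\mathbf 1_{G_i}+o(\|\varphi_i\|)$ in $L^2$, where $G_i=\{\varphi_i>c/3\}$. The function $h_0=\min\{(3\varphi_i/c-1)_+,1\}$ satisfies \eqref{precut}, so $G_i$ has a cut-off $h_i$.

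Now let $\varphi$ be slow, and put $\psi=\varphi\,(1-\sum_i\min\{2h_i,1\})$. By \eqref{cut}, $E(\psi)=o(\|\varphi\|^2)$. The functions $(2h_i-1)_+$ are slow and their supports are disjoint from that of $\psi$. By maximality, $\|\psi\|=o(\|\varphi\|)$. This proves \eqref{step} outside $\bigcup G_i$, where $\psi=\varphi$.

Fix $i$, multiply the measure by a constant so that $|G_i|=1$, and normalize $\|\varphi\|=1$. Choose $c$ so that $h_i(\varphi-c)_+$ and $h_i(\varphi-c)_-$ have equal norms. One of these norms is at most $\|\varphi\|$, so $c$ is bounded. By \eqref{cut}, both functions have energy $o(1)$, so both have norm $o(1)$ by maximality. On $G_i\cap\{h_i\leq\frac14\}$ we have $|\varphi|\leq2|\psi|$. Therefore
\[
\int_{G_i}(\varphi-c)^2\leq16\|h_i(\varphi-c)\|^2+8\|\psi\|^2+2c^2|G_i\cap\{h_i<1\}|=o(1).\qedhere
\]
\end{proof}

We call the sets $G_i$ \emph{clusters} and write $\tG_i$ for their preimages in $\tM$. By a diagonal argument, \eqref{step} has a uniform version: for each $\theta>0$ there is $\lambda(\theta)>0$ such that, for all large $m$,
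\begin{equation}\label{unif}
Q(\varphi)\leq\lambda(\theta)\quad\Longrightarrow\quad
\mathrm{dist}_{L^2}\big(\varphi,\mathrm{span}\{\mathbf 1_{G_i}\}\big)\leq\theta\|\varphi\|.
\end{equation}
After passing to a subsequence, for each $i$ the quantity
\[
\inf\big\{\|D\psi\|/\|\psi\|:\ \psi\neq0,\ \psi=0\text{ outside }\tG_i\big\}
\]
either tends to zero or is bounded away from zero. In the first case we call $G_i$ \emph{active}.

\subsection{Doubling of the spectral profile}
For the rest of this section we fix an active cluster $G$ with cut-off $h$. We multiply the measure by a constant so that $|G|=1$. This does not affect $Q$, \eqref{lich} or \eqref{cut}.

Choose spinors $\psi$ vanishing outside $\tG$ with $\|\psi\|=1$ and $\|D\psi\|\to0$. By \eqref{lich}, $\|\nabla\psi\|\to0$. Hence $\rho_\psi$ is slow, and $\|\rho_\psi-\mathbf 1_G\|\to0$ by \eqref{step}. Choose a lift of each $\gamma\in\Gamma$ to the spinor bundle. The translates of $\psi$ then form a spinor $\Psi_0=(\gamma\psi)_{\gamma\in\Gamma}$ with coefficients in $\ell^2(\Gamma)$, and $|\Psi_0|=\rho_\psi$. Put $\Psi=\Psi_0/\max\{1,|\Psi_0|\}$. The functions $|\Psi|$ and $|\nabla\Psi|\leq|\nabla\Psi_0|$ descend to $M$, and
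\begin{equation}\label{psi}
|\Psi|\leq1,\qquad\int_G(1-|\Psi|^2)+\int_M|\nabla\Psi|^2=o(1).
\end{equation}

Let $\mathcal F$ be the set of non-zero functions $f\geq0$ on $\tM$ which vanish outside $\tG$. The \emph{spectral profile} is the non-increasing function
\[
v(\lambda)=\inf\big\{|\{f>0\}|:\ f\in\mathcal F,\ Q(f)\leq\lambda\big\}.
\]
Fix $\lambda\leq\lambda(\frac12)$ and let $m$ be large. The functions $(|\psi|-a)_+$ with $a>0$ small show that $v(\lambda)<\infty$. Also $v(\lambda)\geq\frac23$, because by \eqref{unif} $\rho_f$ is positive on at least two thirds of $G$.

We will use the following truncation. For $f\in\mathcal F$ put $f^\flat=f\min\{1,2\|f\|/\rho_f\}$. On each fibre this is the projection of $\ell^2(\Gamma)$ onto a ball, which is $1$-Lipschitz. If $Q(f)\leq\lambda(\theta)$, then \eqref{unif} applied to $\rho_f$ gives
\begin{equation}\label{flat}
0\leq f^\flat\leq f,\quad \rho_{f^\flat}\leq2\|f\|,\quad E(f^\flat)\leq E(f),\quad\|f-f^\flat\|\leq\theta\|f\|.
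\end{equation}

\begin{prop}\label{doubling}
There are $K=K(n)$ and $\lambda_*>0$ such that, for each fixed $\lambda\in(0,\lambda_*]$ and all large $m$,
\[
v\big((1-\tfrac1{2n})\lambda\big)\leq Kv(\lambda).
\]
\end{prop}

\begin{proof}
Let $\theta=\theta(n)$ be small and let $\lambda_*=\min\{\lambda(\theta),\lambda(\frac12)\}$. Write $v=v(\lambda)$. Choose $f\in\mathcal F$ with $\|f\|=1$, $E(f)\leq\lambda$ and $|\{f>0\}|\leq2v$. Put
\[
a=\theta(2v)^{-1/2},\qquad f_1=(f^\flat-a)_+ .
\]
Then $\|f_1\|\geq1-2\theta$, $E(f_1)\leq\lambda$ and $\rho_{f_1}\leq2$. Apply Lemma \ref{hardy} on $\tM$ to the set $\{f^\flat\geq a\}$ and the function $\min\{f^\flat/a,1\}$, with $L=6\theta^{-4}$. We obtain a function $\chi$, equal to $1$ on the support of $f_1$, with
\begin{equation}\label{supp}
|\{\chi>0\}|\leq(2+4e^{2L}\theta^{-2})v=:Kv .
\end{equation}

\medskip
\noindent{\bf Step 1.} \emph{An approximate eigenspinor.}
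\medskip

Let $\Theta_0=f_1\Psi$. Since $\rho_{f_1}\leq2$, it follows from \eqref{psi} that
\[
1-3\theta\leq\|\Theta_0\|\leq1,\qquad\|D\Theta_0\|\leq\sqrt\lambda+o(1).
\]
Put $s=(1+10\theta)\sqrt\lambda$ and $y=\theta^3\sqrt\lambda$. By Chebyshev's inequality, the spectral measure of $\Theta_0$ for $D$ gives $[-s,s]$ mass at least $(1-3\theta)^2-(1+10\theta)^{-2}-o(1)\geq\theta$. Hence there is a real number $\mu$ with $|\mu|\leq s$ such that $[\mu-y,\mu+y]$ has mass at least $\theta^4/2$. The spinor
\[
\Theta=(D-\mu-iy)^{-1}\Theta_0
\]
then satisfies $\|\Theta\|^2\geq\theta^4/(4y^2)$, and therefore
\begin{equation}\label{eigen}
\|(D-\mu)\Theta\|\leq\|\Theta_0\|\leq1\leq2\theta\sqrt\lambda\,\|\Theta\|.
\end{equation}
By \eqref{lich}, this gives $\|\nabla\Theta\|^2\leq5\lambda\|\Theta\|^2$.

\medskip
\noindent{\bf Step 2.} \emph{Localization.}
\medskip

Let $\zeta=\chi h$. By \eqref{hardy2} and \eqref{cut},
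\[
\big\||\nabla\zeta|\,\Theta\big\|\leq\big(5L^{-1}\sqrt\lambda+o(1)\big)\|\Theta\|\leq\theta^4\sqrt\lambda\,\|\Theta\|.
\]
Moreover $(1-\zeta)\Theta_0=(1-h)\Theta_0$ has norm $o(1)$, because $\rho_{f_1}\leq2$. We have
\[
(D-\mu-iy)\big((1-\zeta)\Theta\big)=(1-\zeta)\Theta_0-\nabla\zeta\cdot\Theta,
\]
and the resolvent has norm at most $1/y$. Since $\|\Theta\|$ is bounded below by \eqref{eigen}, we obtain $\|(1-\zeta)\Theta\|\leq2\theta\|\Theta\|$. Thus $\Phi=\zeta\Theta$ satisfies $\|\Phi\|\geq\frac12\|\Theta\|$. With $e=(D-\mu)\Phi$, it follows that
\begin{equation}\label{phi}
\|e\|\leq6\theta\sqrt\lambda\,\|\Phi\|,\qquad\|D\Phi\|\leq(1+16\theta)\sqrt\lambda\,\|\Phi\|.
\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{The gain.}
\medskip

The twistor operator $T_\xi\Phi=\nabla_\xi\Phi+\frac1n\,\xi\cdot D\Phi$ satisfies $|T\Phi|^2=|\nabla\Phi|^2-\frac1n|D\Phi|^2$. By \eqref{lich},
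\[
\|T\Phi\|^2\leq(1-\tfrac1n)\|D\Phi\|^2+\ve\|\Phi\|^2 .
\]
Clifford multiplication is skew-adjoint and $\mu$ is real, so $\mathrm{Re}\langle\xi\cdot\mu\Phi,\Phi\rangle=0$. Hence
\[
|\Phi|\,\partial_\xi|\Phi|=\mathrm{Re}\langle T_\xi\Phi,\Phi\rangle-\tfrac1n\mathrm{Re}\langle\xi\cdot e,\Phi\rangle ,
\]
which gives $\big|\nabla|\Phi|\big|\leq|T\Phi|+|e|$. Together with \eqref{phi},
\[
Q(|\Phi|)^{1/2}\leq\Big((1+16\theta)\sqrt{1-\tfrac1n}+6\theta\Big)\sqrt\lambda+o(1).
\]
If $\theta(n)$ is small, this shows $Q(|\Phi|)\leq(1-\frac1{2n})\lambda$ for large $m$. Since $|\Phi|\in\mathcal F$ vanishes outside $\{\chi>0\}$, the proposition follows from \eqref{supp}.
\end{proof}

\subsection{A virtually nilpotent subgroup}
We need the following combination of two results on approximate groups.

\begin{thm}[{\cite[Theorem 5.4]{Tao}, \cite[Theorem 1.6]{BGT}}]\label{bgt}
For each $K\geq1$ there is $c(K)>0$ with the following property. Let $S$ be a finite subset of a group $\Gamma$, and suppose that the equation $s_1s_2=s_3s_4$ has at least $(\#S)^3/K$ solutions in $S$. Then there are a virtually nilpotent subgroup $N\leq\Gamma$ and $z\in\Gamma$ with $\#(S\cap zN)\geq c(K)\,\#S$.
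\end{thm}

The first reference is the non-commutative Balog--Szemer\'edi--Gowers theorem. It places a definite proportion of $S$ in a left translate of a $K'$-approximate group, with $K'$ depending only on $K$. The second covers such an approximate group by boundedly many left cosets of a finitely generated finite-by-nilpotent subgroup, and such a subgroup is virtually nilpotent.

\begin{prop}\label{margulis}
After passing to a subsequence, there is a connected open set $O\subset M$ such that the image of $\pi_1(O)$ in $\Gamma$ is virtually nilpotent, and $G$ has a cut-off which vanishes outside a compact subset of $O$.
\end{prop}

\begin{proof}
Put $B=10^8$. Iterating Proposition \ref{doubling} and using a diagonal argument, we find a constant $K_1=K_1(n)$ and a sequence $\lambda=\lambda_m\to0$ with
\begin{equation}\label{dbl}
0<v(\lambda)\leq K_1v(B\lambda)<\infty .
\end{equation}
Below, $c,c',c''$ are positive constants depending only on $n$.

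\medskip
\noindent{\bf Step 1.} \emph{There are $u\in\mathcal F$ and $0<V\leq2v(\lambda)$ such that}
\begin{equation}\label{u}
u\leq1,\quad\rho_u^2\leq4V,\quad\int u^2\leq V,\quad\int u^4\geq\frac V{50},\quad E(u)\leq40\lambda V .
\end{equation}

Choose $f\in\mathcal F$ with $Q(f)\leq\lambda$ and $|\{f>0\}|\leq2v(\lambda)$. For $l\in\mathbb Z$ let $A_l=\{f>2^l\}$ and $u_l=\min\{(2^{-l}f-1)_+,1\}$. Then
\[
\sum_l4^l\big(|A_l|+\lambda^{-1}E(u_l)\big)\leq\tfrac73\|f\|^2,\qquad\sum_l4^l|A_{l+1}|\geq\tfrac1{16}\|f\|^2 .
\]
So $|A_l|+\lambda^{-1}E(u_l)<40|A_{l+1}|$ for some $l$. Put $V=\int u_l^2$. Since $u_l=1$ on $A_{l+1}$, we have $|A_{l+1}|\leq\int u_l^4\leq V\leq|A_l|$. Now take $u=u_l^\flat$. As $Q(u_l)\leq40\lambda\to0$, \eqref{flat} gives $\|u-u_l\|=o(\sqrt V)$, and \eqref{u} follows for large $m$.

\medskip
\noindent{\bf Step 2.} \emph{Let $p=u^2$ and $b(\gamma)=\int_{\tM}p(x)p(\gamma x)$. There is a virtually nilpotent subgroup $N\leq\Gamma$ with}
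\begin{equation}\label{N}
\sum_{\gamma\in N}b(\gamma)\geq c''V^2 .
\end{equation}

Write $p_\gamma(x)=p(x)p(\gamma x)$. By \eqref{u},
\begin{equation}\label{sums}
\sum_\gamma b(\gamma)\leq4V^2,\qquad\sum_\gamma E(p_\gamma)\leq16V\,E(p)\leq2560\lambda V^2 .
\end{equation}
Since $|G|=1$, the Cauchy--Schwarz inequality gives
\[
\sum_\gamma\int_{\tM}p_\gamma^2=\int_G\Big(\sum_\gamma p(\gamma x)^2\Big)^2\geq\Big(\int_{\tM}p^2\Big)^2\geq\frac{V^2}{2500}.
\]
Let $S_0$ be the set of those $\gamma$ for which $p_\gamma\neq0$ and
\[
b(\gamma)+\lambda^{-1}E(p_\gamma)\leq\frac B2\int p_\gamma^2 .
\]
By \eqref{sums}, the elements outside $S_0$ contribute at most $V^2/5000$ to $\sum\int p_\gamma^2$. Each term is at most $V$, so $\#S_0\geq V/5000$.

For $\gamma\in S_0$, the function $q=(p_\gamma-\frac1{2B})_+$ satisfies
\[
\int q^2\geq\int p_\gamma^2-\frac{b(\gamma)}B\geq\frac12\int p_\gamma^2 .
\]
Thus $q\in\mathcal F$ and $Q(q)\leq B\lambda$. Consequently $v(B\lambda)\leq|\{q>0\}|\leq2B\,b(\gamma)$, and \eqref{dbl} gives $b(\gamma)\geq V/(4BK_1)$. Hence, for a suitable $c$, the set
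\[
S=\{\gamma\in\Gamma:\ b(\gamma)\geq cV\}
\]
satisfies $\#S\geq cV$. It is symmetric, and it is finite by \eqref{sums}.

The inner product of the translates $\gamma p$ and $\gamma'p$ is $b(\gamma^{-1}\gamma')$. For $S'\subset S$, pair $\sum_{\gamma\in S'}\gamma p$ with $p$ and use $\|p\|^2\leq V$. This gives
\begin{equation}\label{pd}
\sum_{\gamma,\gamma'\in S'}b(\gamma^{-1}\gamma')\geq c^2(\#S')^2V .
\end{equation}
Let $m_z$ be the number of pairs $(\gamma,\gamma')\in S^2$ with $\gamma^{-1}\gamma'=z$. Since $b\leq V$, we have $\sum b^2\leq4V^3$. By \eqref{pd} with $S'=S$ and the Cauchy--Schwarz inequality,
\[
\sum_zm_z^2\geq\frac{c^4(\#S)^4}{4V}\geq\frac{c^5}4(\#S)^3 .
\]
Theorem \ref{bgt} therefore gives $N$ and $z$ such that $S'=S\cap zN$ has at least $c'V$ elements. For this $S'$, the products in \eqref{pd} lie in $N$, and each element of $N$ occurs at most $\#S'$ times. This proves \eqref{N}.

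\medskip
\noindent{\bf Step 3.} \emph{Construction of $O$.}
\medskip

On the covering $N\backslash\tM$ of $M$ define
\[
F(x)=\Big(V^{-1}\sum_{\nu\in N}u(\nu x)^2\Big)^{1/2}.
\]
It vanishes outside the preimage of $G$. By \eqref{u}, $\|F\|\leq1$ and $E(F)\to0$, and the sum of $F^2$ over each fibre is at most $4$. By \eqref{N}, $\int F^4\geq c''$. Hence the fibrewise maximum of $F$ has squared $L^2(M)$ norm at least $c''/4$.

Choose a compactly supported Lipschitz function $F'\geq0$ with $\|F-F'\|_{W^{1,2}}\to0$. For $x\in M$, let $F_1(x)\geq F_2(x)\geq\cdots$ be the values of $F'$ on the fibre over $x$, completed by zeros if the fibre is finite. Each $F_l$ is Lipschitz, has energy $o(1)$, and has norm $o(1)$ outside $G$. By \eqref{step}, along a subsequence there are constants $a_l$ with $\|F_l-a_l\mathbf 1_G\|\to0$ for each $l$. Here $a_1>0$ and $\sum a_l^2\leq1$, so $a_l>a_{l+1}$ for some $l$. The Lipschitz function
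\[
d=\frac{F_l-F_{l+1}}{a_l-a_{l+1}}\geq0
\]
satisfies $E(d)\to0$ and $\|d-\mathbf 1_G\|\to0$.

Over the open set $\{d>0\}$, the $l$ points of each fibre at which $F'$ is largest are well defined and form an $l$-sheeted subcovering. Let $O$ be a component of $\{d>0\}$. The image of $\pi_1(O)$ in $\Gamma$ then preserves an $l$-element subset of $N\backslash\Gamma$. It thus has a subgroup of finite index contained in a conjugate of $N$, and so it is virtually nilpotent.

If $O'$ is any union of components of $\{d>0\}$, then $d\,\mathbf 1_{O'}$ has energy $o(1)$ and is $L^2$-close to $\mathbf 1_{G\cap O'}$. By \eqref{step}, $|G\cap O'|\cdot|G\setminus O'|\to0$. If every component met $G$ in measure less than $\frac12$, we could choose $O'$ with $\frac14\leq|G\cap O'|\leq\frac34$. Hence there is a component $O$ with $|G\setminus O|\to0$. The function
\[
h_0=h\cdot\min\{(2d-1)_+,1\}\cdot\mathbf 1_O
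\]
satisfies \eqref{precut} and vanishes outside the compact set $O\cap\{d\geq\frac12\}$. It yields the required cut-off.
\end{proof}

\section{Stability on aspherical manifolds}\label{stability}

In this section we prove Theorems \ref{main} and \ref{main2}. We first treat a more general situation. Let $M^n$ be closed, connected and oriented, and let $\tM\to M$ be a connected regular covering with deck group $\Gamma$. Suppose that $\tM$ has a spin structure to which every deck transformation lifts. This is the case if $M$ is spin, or if $\tM$ is contractible. The lifts form a central extension $\hG$ of $\Gamma$ by $\mathbb Z/2$, and we write $\hH$ for the preimage in $\hG$ of a subgroup $H\leq\Gamma$.

We recall the description of the higher index $\ind(D)\in K_n(C_r^*\hG)$, see \cite{BCH,Roe}. The compactly supported $L^2$ spinors on $\tM$ complete to a Hilbert $C^*_r\hG$-module $\cE$. Its algebra of compact operators $\cK(\cE)$ is the closure of the invariant smoothing operators of finite propagation, in the operator norm on $L^2(\tM)$. For every $t>0$ it contains
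\[
r=(tD+i)^{-1}.
\]
If $n$ is odd, $\ind(D)$ is the class of the Cayley transform $1-2ir$. If $n$ is even, let $\Upsilon$ be the grading operator. Then $\Upsilon r\Upsilon=-r^*$, and $\Upsilon(1-2ir)$ is a self-adjoint unitary. Up to sign, $\ind(D)$ is the difference of the positive spectral projections of this operator and of $\Upsilon$.

\begin{thm}\label{index}
For all $n\geq2$ and $k\geq1$ there is $\ve(n,k)>0$ with the following property. Let $\tM\to M^n$ be as above, and suppose that $R(g)\geq-\ve(n,k)\lambda_k(M,g)$. Then there are at most $k$ virtually nilpotent subgroups $H_i\leq\Gamma$ such that $\ind(D)$ lies in the sum of the images of the maps
\[
K_n(C^*_r\hH_i)\longrightarrow K_n(C^*_r\hG).
\]
\end{thm}

\begin{proof}
Suppose not. After rescaling, there is a sequence of counterexamples which satisfies {\bf (A)}. Let $G_i$ be the clusters of Lemma \ref{cluster}. For each active cluster, let $O_i$ and the cut-off $h_i$ be given by Proposition \ref{margulis}, and let $H_i$ be the image of $\pi_1(O_i)$ in $\Gamma$. Put
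\[
\zeta=\sum_{G_i\text{ active}}h_i .
\]
By \eqref{cut}, there is $\delta\to0$ such that all spinors $\psi$ on $\tM$ satisfy
\begin{equation}\label{zeta}
\int|\nabla\zeta|^2|\psi|^2\leq\delta\big(\|\nabla\psi\|^2+\|\psi\|^2\big).
\end{equation}
Choose $t\to\infty$ with $t^2\delta\to0$, and let $r=(tD+i)^{-1}$. Then $\|r\|\leq1$ and $\|Dr\|\leq1/t$, and the same bounds hold for $r^*$.

\begin{claim}\label{c1}
$\|(1-\zeta)r^*\|\to0$.
\end{claim}

\begin{proof}
Otherwise there are spinors $\psi=r^*\phi$ with $\|\phi\|=1$ for which $\|(1-\zeta)\psi\|$ is bounded away from zero. Then $\|D\psi\|=o(\|\psi\|)$, so $\rho_\psi$ is slow by \eqref{lich}. By \eqref{step} and \eqref{cut},
\[
\Big\|\Big(1-\sum_{i=1}^jh_i\Big)\psi\Big\|\to0 .
\]
If $G_i$ is not active, then $\|D(h_i\psi)\|\to0$ by \eqref{cut}, and this forces $\|h_i\psi\|\to0$. Hence $\|(1-\zeta)\psi\|\to0$, a contradiction.
\end{proof}

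For each active $i$ and each component of the preimage of $O_i$ in $\tM$, restrict $h_i$ to that component and extend it by zero. Call the resulting functions $\eta_\alpha$. They have disjoint supports, they are permuted by $\Gamma$, and $\sum\eta_\alpha^2=\zeta^2$. Since $h_i$ vanishes outside a compact subset of $O_i$, they act on $W^{1,2}$, and $\sum|\nabla\eta_\alpha|^2=|\nabla\zeta|^2$. Define
\[
r_0=\sum_\alpha\eta_\alpha\,r\,\eta_\alpha .
\]

\begin{claim}\label{c2}
$\|r-r_0\|\to0$.
\end{claim}

\begin{proof}
We have $\eta_\alpha r-r\eta_\alpha=t\,r\,(\nabla\eta_\alpha\cdot)\,r$. Thus, for any $\phi\in L^2$,
\[
r_0\phi-r\zeta^2\phi=t\,r\sum_\alpha\nabla\eta_\alpha\cdot r\eta_\alpha\phi .
\]
The terms of the sum have disjoint supports. By \eqref{zeta} and \eqref{lich}, the squared norm of the sum is at most
\[
\delta\sum_\alpha\big(\|\nabla r\eta_\alpha\phi\|^2+\|r\eta_\alpha\phi\|^2\big)\leq3\delta\sum_\alpha\|\eta_\alpha\phi\|^2\leq3\delta\|\phi\|^2 .
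\]
So $\|r_0-r\zeta^2\|\leq t\sqrt{3\delta}\to0$. On the other hand, $\|r(1-\zeta^2)\|\leq2\|(1-\zeta)r^*\|\to0$ by Claim \ref{c1}.
\end{proof}

For each active $i$, choose one function $\eta$ among the $\eta_\alpha$ that lie over $O_i$. After conjugating $H_i$, the stabilizer of the corresponding component is $H_i$, and the support of $\eta$ has compact closure modulo $H_i$. The spinors supported in $\{\eta>0\}$ complete to a Hilbert $C^*_r\hH_i$-module $\cE_i$. Approximating $r$ by invariant smoothing operators of finite propagation shows that $\eta r\eta\in\cK(\cE_i)$.

The induced modules $\cE_i\otimes_{C^*_r\hH_i}C^*_r\hG$ are the mutually orthogonal direct summands of $\cE$ consisting of spinors supported in the preimages of the sets $\{h_i>0\}$. On the $i$-th summand, $r_0$ is the operator induced from $\eta r\eta$. On the orthogonal complement of these summands, $r_0$ vanishes.

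Take $m$ so large that $\|r-r_0\|<\frac12$, and put $r_s=(1-s)r_0+sr$ for $s\in[0,1]$. The operators $1-2ir_s$ are invertible, because $1-2ir$ is unitary. If $n$ is even, then $\Upsilon r_s\Upsilon=-r_s^*$, so the operators $\Upsilon(1-2ir_s)$ are also self-adjoint. In both parities, $\ind(D)$ can therefore be computed with $r_0$ in place of $r$. By the description of $r_0$ above, it is a sum of classes induced from the groups $K_n(C^*_r\hH_i)$. This contradicts the choice of the sequence.
\end{proof}

We now pass from the index to the fundamental group.

\begin{cor}\label{nil}
Let $X$ be a closed oriented aspherical $n$-manifold with admissible fundamental group. Let $M=X$, or let $M$ be a closed connected spin $n$-manifold with a map $\varphi:M\to X$ of non-zero degree. If $M$ has a metric with $R(g)\geq-\ve(n,k)\lambda_k(M,g)$, then $\pi_1(X)$ is virtually nilpotent.
\end{cor}

\begin{proof}
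In the first case let $\varphi$ be the identity. Put $\Pi=\pi_1(X)$ and $\Gamma=\varphi_*\pi_1(M)$, and let $\tM$ be the corresponding $\Gamma$-covering of $M$. Then $\hG$ is a subgroup of a central extension $\widehat\Pi$ of $\Pi$ by $\mathbb Z/2$. Namely, $\widehat\Pi=\hG$ in the first case and $\widehat\Pi=\Pi\times\mathbb Z/2$ in the second. Since $\Pi$ is torsion-free, the universal cover $\tX$ is a classifying space for proper actions of $\widehat\Pi$ and of each of its subgroups.

For a subgroup $J\leq\widehat\Pi$, let $K_n^J(\tX)$ denote equivariant $K$-homology with $J$-compact supports. Pushing the class of $D$ forward to $\tX$ and inducing, we obtain a class $x\in K_n^{\widehat\Pi}(\tX)$. Its image under the assembly map is the image of $\ind(D)$ in $K_n(C^*_r\widehat\Pi)$.

Let $H_i$ be the subgroups given by Theorem \ref{index}. The groups $\hH_i$ are amenable, so their assembly maps are isomorphisms \cite{HK}. Assembly commutes with induction, and it is rationally injective for $\widehat\Pi$. Hence there are classes $x_i\in K_n^{\hH_i}(\tX)$ such that
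\begin{equation}\label{torsion}
x-\sum_i\mathrm{Ind}\,x_i\quad\text{is a torsion element of }K_n^{\widehat\Pi}(\tX).
\end{equation}

Forget the group action and restrict to an open coordinate ball $U\subset\tX$. This defines a degree, with values in $KK_n(C_0(U),\mathbb C)\cong\mathbb Z$, for every locally finite $K$-homology class of $\tX$. It does not depend on $U$, because $\tX$ is connected and oriented. The degree of $x$ is $\pm\deg\varphi\neq0$.

The class $x_i$ is supported on a closed set $Y_i\subset\tX$ which is compact modulo $H_i$. Suppose that $H_i$ has infinite index in $\Pi$. Then $Y_i\neq\tX$, so $x_i$ and all its translates have degree zero. The class $\mathrm{Ind}\,x_i$ is a locally finite sum of such translates, so it has degree zero as well. By \eqref{torsion}, this cannot happen for every $i$. Thus some $H_i$ has finite index in $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
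By Corollary \ref{nil}, $\pi_1(M)$ is virtually nilpotent. It is finitely generated and torsion-free, so it is the fundamental group of an infranilmanifold \cite{Dek}, and $M$ is homotopy equivalent to that manifold. The two are homeomorphic by \cite{FH} if $n\geq5$, by \cite{FQ} if $n=4$, by geometrization if $n=3$, and by the classification of surfaces if $n=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The manifold $X$ is aspherical, and $\pi_1(X)$ is admissible by \cite{Kas}. A closed manifold of non-positive sectional curvature with virtually solvable fundamental group is flat \cite{GW}. Hence $\pi_1(X)$ is not virtually nilpotent. By Corollary \ref{nil}, every metric on $M$ satisfies $\min R(g)<-\ve(n,k)\lambda_k(M,g)$. If $R(g)\geq-1$, this gives $\lambda_k(M,g)<\ve(n,k)^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK} B. Allen, E. Bryden, D. Kazaras, \emph{Stability of the positive mass theorem and torus rigidity theorems under integral curvature bounds}, arXiv:2210.04340.

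\bibitem{AS} B. Ammann, C. Sprouse, \emph{Manifolds with small Dirac eigenvalues are nilmanifolds}, Ann. Global Anal. Geom. 31 (2007).

\bibitem{BCH} P. Baum, A. Connes, N. Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994).

\bibitem{BGT} E. Breuillard, B. Green, T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem{BC} E. Bryden, L. Chen, \emph{Stability for a class of three-tori with small negative scalar curvature}, arXiv:2404.12795.

\bibitem{BX} E. Bryden, Z. Xie, \emph{Torus and positive mass stability for metrics with Ricci curvature lower bound}, arXiv:2608.09067.

\bibitem{CL} J. Chu, M.-C. Lee, \emph{Conformal tori with almost non-negative scalar curvature}, arXiv:2103.07003.

\bibitem{Dek} K. Dekimpe, \emph{Almost-Bieberbach groups: affine and polynomial structures}, Lecture Notes in Math. 1639, Springer, 1996.

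\bibitem{FH} F. T. Farrell, W.-C. Hsiang, \emph{Topological characterization of flat and almost flat Riemannian manifolds $M^n$ $(n\neq3,4)$}, Amer. J. Math. 105 (1983).

\bibitem{FQ} M. Freedman, F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{Fr} T. Friedrich, \emph{Dirac operators in Riemannian geometry}, Grad. Stud. Math. 25, AMS, 2000.

\bibitem{FY} K. Fukaya, T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

\bibitem{GW} D. Gromoll, J. Wolf, \emph{Some relations between the metric structure and the algebraic structure of the fundamental group in manifolds of nonpositive curvature}, Bull. Amer. Math. Soc. 77 (1971).

\bibitem{G78} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

\bibitem{G14} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

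\bibitem{GL80} M. Gromov, H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. 111 (1980).

\bibitem{GL83} M. Gromov, H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).

\bibitem{GHW} E. Guentner, N. Higson, S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).

\bibitem{Ham} Y. O. Hamidoune, \emph{An isoperimetric method in additive theory}, J. Algebra 179 (1996).

\bibitem{HK} N. Higson, G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{HKMPR} S. Honda, C. Ketterer, I. Mondello, R. Perales, C. Rigoni, \emph{Gromov--Hausdorff stability of tori under Ricci and integral scalar curvature bounds}, arXiv:2311.01342.

\bibitem{KW} V. Kapovitch, B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

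\bibitem{Kas} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem{KX} D. Kazaras, K. Xu, \emph{Codimension 2 drawstrings with scalar curvature lower bounds}, arXiv:2501.09149.

\bibitem{LNN} M.-C. Lee, A. Naber, R. Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).

\bibitem{LY} P. Li, S.-T. Yau, \emph{Estimates of eigenvalues of a compact Riemannian manifold}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, 2026, github.com/openai/math.

\bibitem{Roe} J. Roe, \emph{Comparing analytic assembly maps}, Q. J. Math. 53 (2002).

\bibitem{Ros} J. Rosenberg, \emph{$C^*$-algebras, positive scalar curvature, and the Novikov conjecture}, Publ. Math. IH\'ES 58 (1983).

\bibitem{Ruh} E. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982).

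\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).

\bibitem{STY} G. Skandalis, J.-L. Tu, G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002).

\bibitem{Sor} C. Sormani, \emph{Scalar curvature and intrinsic flat convergence}, in: Measure theory in non-smooth spaces, De Gruyter, 2017.

\bibitem{Tao} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008).

\bibitem{WZ} J. Wang, B. Zhu, \emph{Scalar curvature, sharp bottom spectrum and geometric rigidity}, arXiv:2606.11957.

\end{thebibliography}

\end{document}
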